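\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KS}{\textnormal{\textsc{0-1-Knapsack}}}
\newcommand{\UKS}{\textnormal{\textsc{Unbounded Knapsack}}}
\newcommand{\MinConv}{\textnormal{\textsc{MinConv}}}

\begin{document}

\title{Beating Bellman's Algorithm for Knapsack\\ via Sparse Compatibility Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We obtain polynomially faster algorithms for Knapsack problems whose number of items $n$ is polynomially smaller than the capacity $W$:
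\begin{itemize}
\item \emph{0-1-Knapsack:} The classic dynamic program takes time $O(nW)$ [Bellman~'57]. The exponent $1.5$ is attainable when the profits are small, in time $\Ot(n+(W+\OPT)^{1.5})$ [Bringmann, Cassis~'22]. We achieve time $\Ot(n^2+W^{1.5})$ for \emph{arbitrary} profits. This beats Bellman's algorithm throughout the range $\sqrt W\ll n\ll W$, by a factor of up to $W^{1/4}$.

\item \emph{Unbounded Knapsack:} With $w_{\max}$ the largest weight, time $\Ot(n\,w_{\max})$ is known [Chan, He~'22]. We achieve deterministic time $\Ot(n^j+w_{\max}^{1+1/j})$ for every constant integer $j\ge2$. For $n=w_{\max}^\gamma$ with $0<\gamma<1$ this is polynomially faster unless $1/\gamma$ is an integer. The algorithm extends to integer programs with a constant number of constraints. For profits at most $p_{\max}$ we also improve time $\Ot(n+(w_{\max}+p_{\max})^{1.5})$ to $\Ot(n+\sqrt n\,(w_{\max}+p_{\max}))$.

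\item \emph{Approximating Unbounded Knapsack:} We give an FPTAS with running time $\Ot(n^j+(1/\eps)^{1+1/j})$. With resource augmentation we achieve time $\Ot(n+\sqrt n/\eps)$.
\end{itemize}
The algorithms for arbitrary profits are combinatorial. The main idea is that very few pairs of items can be consecutive in an optimal solution: one graph with $\Ot(W)$ arcs suffices to guide the dynamic program for all capacities at once.
\end{abstract}

\section{Introduction}

This paper gives faster exact and approximate algorithms for Knapsack instances with few items and large numbers.

\paragraph*{Pseudopolynomial Algorithms for \KS{}}
An instance of \KS{} consists of $n$ items, with weights $w_i$ and profits $p_i$, and a capacity $W$. We look for a most profitable subset of weight at most $W$, and denote its profit by $\OPT$. Bellman~\cite{Bel57} solved the problem in time $O(nW)$.

Table~\ref{tab:times} lists some of the later algorithms. Each of the polynomial improvements in it needs a favorable feature of the instance: the largest weight $w_{\max}$ is much smaller than $W$, or weights repeat, or profits are small, or $n$ is close to $W$. For instance, Bringmann and Cassis~\cite{BC22} obtained time $\Ot(n+(W+\OPT)^{1.5})$ for small profits. For $n=W^{3/4}$ items with unrestricted weights and profits, all earlier bounds in the table are at least $W^{7/4-o(1)}$. We show that the exponent $1.5$ can be reached here without any assumption on the profits.

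\begin{theorem}\label{thm:01}
\KS{} with $D$ distinct weights can be solved with high probability in time $\Ot(n+D^2+W^{1.5})$, and hence in time $\Ot(n^2+W^{1.5})$. Within this time we obtain the optimal profit for every capacity $0,\dots,W$. The problem can also be solved with high probability in time $\Ot(n^2+\OPT^{1.5})$.
\end{theorem}

For $n=W^\gamma$ this is polynomially faster than Bellman's algorithm whenever $1/2<\gamma<1$.

\begin{table}[t]
\caption{Selected pseudopolynomial algorithms for \KS{}. Here $D\le n$ is the number of distinct weights, $p_{\max}$ is the largest profit, and $\delta>0$ stands for a small constant.}\label{tab:times}
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|ll|}
\hline
Running Time & Reference\\
\hline
$O(n\cdot\min\{W,\OPT\})$ & \cite{Bel57}\\
$O(n+nW\log\log\log n/\log\log n)$ & \cite{Faster26}\\
$\Ot(n+DW)$ & \cite{KP04,AT19}\\
$\Ot(n^{1.5}w_{\max})$ & \cite{HX24}\\
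$\Ot(n+(W+\OPT)^{1.5})$ & \cite{BC22}\\
$\Ot(n+W\sqrt{p_{\max}})$ & \cite{BDP24}\\
$\Ot(n+w_{\max}^2)$ & \cite{Bri24,Jin24}\\
$\Ot(n+w_{\max}^{2-\delta})$ & \cite{AV26,Zho26}\\
$\Ot(n+D^2+W^{1.5})$ & \textbf{Theorem~\ref{thm:01}}\\
\hline
\end{tabular}
\end{table}

\paragraph*{Pseudopolynomial Algorithms for \UKS{}}
In \UKS{} an item may be packed any number of times. The problem can be solved in time $\Ot(n+w_{\max}^2)$~\cite{AT19,JR19}, and Chan and He~\cite{CH22} achieved time $\Ot(n\,w_{\max})$. Both bounds also hold with $p_{\max}$ in place of $w_{\max}$. Here we obtain a whole sequence of algorithms.

\begin{theorem}\label{thm:unb}
For every constant integer $j\ge2$, \UKS{} can be solved deterministically in time $\Ot(n^j+\min\{w_{\max},p_{\max}\}^{1+1/j})$.
\end{theorem}

For $n=w_{\max}^\gamma$ with $1/j<\gamma<1/(j-1)$ this is polynomially below $n\,w_{\max}$. Thus we improve on Chan and He for all $\gamma\in(0,1)$ except $1/2,1/3,1/4,\dots$. More generally, we solve integer programs $\max\{p^Tx : Ax=b,\ x\in\N^n\}$ with $m=O(1)$ constraints and matrix entries bounded by $\Delta$ in time $\Ot(n^j+\Delta^{m(1+1/j)})$, see Theorem~\ref{thm:ilp}. For comparison, the algorithm of Jansen and Rohwedder~\cite{JR19} takes time $\Ot(n+\Delta^{2m})$.

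For small weights and profits, Bringmann and Cassis~\cite{BC22} gave time $\Ot(n+(w_{\max}+p_{\max})^{1.5})$. Since only one item of each weight is needed, we may assume $n\le w_{\max}$. So the next bound is never worse than theirs, and it has no exceptional exponents.

\begin{theorem}\label{thm:small}
\UKS{} can be solved in expected time $\Ot(n+\sqrt n\,(w_{\max}+p_{\max}))$.
\end{theorem}

\paragraph*{Approximation Schemes}
An FPTAS returns a solution of weight at most $W$ and profit at least $(1-\eps)\OPT$. A \emph{weak} approximation scheme may use weight up to $(1+\eps)W$. For \UKS{}, FPTASs with running times $\Ot(n/\eps)$ and $\Ot(n+1/\eps^2)$ are known, see~\cite{JK18,BC22}. The exponent $2$ was recently lowered to $1.981$, even for \KS{}~\cite{CLMZ26}. Weak approximation is possible in time $\Ot(n+1/\eps^{1.5})$~\cite{BC22}.

\begin{theorem}\label{thm:apx}
For every constant integer $j\ge2$, \UKS{} has a deterministic FPTAS with running time $\Ot(n^j+(1/\eps)^{1+1/j})$. It also has a weak approximation scheme with expected running time $\Ot(n+\sqrt n/\eps)$.
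\end{theorem}

In particular, for $n\le(1/\eps)^{3/4}$ the running time of~\cite{BC22} is attainable without resource augmentation.

\paragraph*{The Role of Min-Plus-Convolution}
The \MinConv{} problem asks for $C[k]=\min_i (A[i]+B[k-i])$, given two sequences of length $n$. It is subquadratically equivalent to Knapsack with $W=O(n)$~\cite{CMWW19,KPS17}, which was the main evidence for the optimality of Bellman's algorithm. Alman and Vassilevska Williams~\cite{AV26} recently found truly subquadratic algebraic algorithms for 3SUM and \MinConv{}. The smallest 3SUM exponent that we know from the literature is $1.921$~\cite{Sum26}. Even a lossless transfer of this exponent to Knapsack would be slower than Theorem~\ref{thm:01} for all $n\le W^{0.96}$.

The reductions from \MinConv{} create instances with $n\approx W$, and in these instances the work lies in comparing all pairs of items. Theorem~\ref{thm:01} shows that, once all pairs have been compared, time $\Ot(W^{1.5})$ suffices for everything else.

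\paragraph*{What remains open?}
We obtain no improvement when $n\approx W$. In particular, we do not lower the exponent $1.5$ of \MinConv{} on bounded monotone sequences~\cite{CDXZ22}, on which the algorithms of~\cite{BC22} rest. We also do not know whether Theorem~\ref{thm:unb} extends to \KS{} for $j\ge3$.

\subsection{Technical Overview}

\paragraph*{Exact algorithm for \KS{}}
Suppose first that the weights are distinct and lie in $[w,2w)$, so that a solution has at most $K=W/w$ items. Different pairs with the same total weight are disjoint. Hence a pair inside an optimal solution is among the $K$ most profitable pairs of its weight, because otherwise some better pair is unused and could replace it. There are $O(w)$ possible total weights, so only $O(W)$ pairs survive. They form the \emph{compatibility graph}.

Only $O(\sqrt W)$ items have degree above $\sqrt W$. We set them aside and add them at the end in time $O(W)$ each. On the other items we run Bellman's algorithm, but a table entry is extended only by neighbors of its last item. An entry changes over time, so it could still be a candidate for every item. We prevent this by processing the items in random order. Then each table cell is extended $\Ot(\sqrt W)$ times in expectation.

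Two difficulties remain. First, a solution may contain many light items, so the replacement argument is too weak for pairs of a heavy and a light item. We need such a pair only when the light item is the \emph{first} one of its weight class in the solution. All earlier items of that class are then unused, and random levels turn this into a bound of $\Ot(W)$ arcs. Second, pairs of equal total weight overlap when weights repeat. We therefore build the graph only on the best item of each weight, and add further items of that weight in later phases. Section~\ref{sec:01} gives the details.

Splitting by degree is familiar from triangle listing~\cite{CN85,AYZ97}. Our count of arcs resembles the sampling lemma of Karger, Klein and Tarjan~\cite{KKT95}. Adding items of equal weight in order of their rank, guided by the weights that a partial solution already uses, is an idea of Jin~\cite{Jin24}.

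\paragraph*{Exact algorithms for \UKS{}}
With consistent tie-breaking, every part of an optimal unbounded solution is optimal for its own weight. This implies that the support has logarithmic size~\cite{ES06}, and Deng, Mao and Zhong~\cite{DMZ23} used it to recover optimal solutions from their supports. What we add in Section~\ref{sec:unb} is a faster way to find the supports. Each support is a clique in the $j$-uniform hypergraph that contains the best $j$-set of every weight. This hypergraph has $O(w_{\max})$ edges, and after orienting it each partial support has only $O(w_{\max}^{1/j})$ extensions to try. Similar counting bounds the number of candidates in frequent itemset mining~\cite{GGV05}.

In Section~\ref{sec:small} we combine a doubling recursion in the style of Chan and He~\cite{CH22} with the modular counting method of Chi, Duan, Xie and Zhang~\cite{CDXZ22}. One operand of each convolution is the item set itself, and we show that the method benefits from its sparsity.

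\paragraph*{Approximating \UKS{}}
Some near-optimal solution consists of $O(\log^2(1/\eps))$ bundles of identical items. Rounding bundles instead of items yields numbers of size $\Ot(1/\eps)$, to which we apply the exact algorithms (Section~\ref{sec:apx}).

\section{Preliminaries}

Let $\N=\{0,1,\dots\}$ and $[t]=\{0,\dots,t\}$. Logarithms have base $2$. The notation $\Ot$ hides factors that are polylogarithmic in $n$, in $1/\eps$, and in the magnitude of the input numbers. Weights are integers with $1\le w_i\le W$. Profits are positive integers unless stated otherwise. For a set or multiset $X$ of items, $w(X)$ and $p(X)$ are its total weight and profit. We identify multisets with vectors $x\in\N^n$, write $\supp(x)$ for the support, and write $\one_Y$ for the indicator vector of a set $Y$.

For both Knapsack variants, the greedy algorithm finds in time $\Ot(n)$ a value $P_0$ with $P_0\le\OPT\le2P_0$. In the unbounded case it packs as many copies as possible of an item maximizing $p_i/w_i$, and then also $\OPT\le P_0+p_{\max}$.

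We use three known tools.

\begin{lemma}[Isolation Lemma~\cite{MVV87}]\label{lem:iso}
Let $\mathcal F$ be a nonempty family of subsets of $\{1,\dots,n\}$, and let $\pi_1,\dots,\pi_n$ be independent and uniform in $\{1,\dots,R\}$. With probability at least $1-n/R$, exactly one $X\in\mathcal F$ maximizes $\sum_{i\in X}\pi_i$.
\end{lemma}

\begin{lemma}[Items of Equal Weight~\cite{KP04,AT19}]\label{lem:equal}
Given an array $F[0,\dots,W]$ over $\Z\cup\{-\infty\}$, a weight $w\ge1$ and integers $p_1\ge\dots\ge p_s$, the values
\[
F'[c]=\max_{0\le i\le\min\{s,\,c/w\}}\big(F[c-iw]+p_1+\dots+p_i\big),\qquad c\in[W],
\]
and maximizing indices $i$ can be computed in time $O(W+s)$.
\end{lemma}

\begin{lemma}[Steinitz Lemma~\cite{GS80}]\label{lem:steinitz}
Vectors in $\mathbb R^m$ that have norm at most $R$ and sum to zero can be ordered so that every prefix sum has norm at most $mR$.
\end{lemma}

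\section{Exact Algorithm for \KS{}}\label{sec:01}

The goal of this section is the following statement.

\begin{theorem}\label{thm:exactweight}
Given $n$ items with $D$ distinct weights and integer profits of any sign, we can compute for every $c\in[W]$ the largest profit of a subset of weight exactly $c$ (or $-\infty$ if there is none), with high probability in time $\Ot(n+D^2+W^{1.5})$.
\end{theorem}

Taking prefix maxima gives the first part of Theorem~\ref{thm:01}. For the second part, apply Theorem~\ref{thm:exactweight} with weights $p_i$, profits $-w_i$ and capacity $2P_0$. This yields the minimum weight of a subset of each profit up to $2P_0$, and $\OPT$ is the largest profit whose minimum weight is at most $W$.

\subsection{Preparations}

Replace each profit $p_i$ by $(nR+1)p_i+\pi_i$, where $\pi_i$ is uniform in $\{1,\dots,R\}$ and $R$ is a sufficiently large polynomial in $n+W$. The original profit of a set is recovered by dividing by $nR+1$ and rounding down. Call $c\in[W]$ \emph{attainable} if some subset has weight $c$. Apply Lemma~\ref{lem:iso} to the originally optimal subsets of each attainable weight. By a union bound, with high probability every attainable $c$ now has a unique most profitable subset $S_c$ of weight $c$. We fix the new profits and assume this event. Its failure is the only way in which the algorithm can return a wrong answer.

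\begin{fact}[Exchange]\label{fact:ex}
Let $X\subseteq S_c$. If $Y\ne X$ has weight $w(X)$ and is disjoint from $S_c\setminus X$, then $p(Y)<p(X)$.
\end{fact}
\begin{proof}
The set $(S_c\setminus X)\cup Y$ has weight $c$ and differs from $S_c$.
\end{proof}

Sort the items of each weight by non-increasing profit. The position of an item in this order is its \emph{rank}. A set is \emph{closed} if, along with any item, it contains all items of the same weight and smaller rank. By Fact~\ref{fact:ex}, every $S_c$ is closed.

A \emph{leader} is an item of rank $1$ and weight greater than $\sqrt W$. There are at most $D$ leaders, and their weights are distinct. Hence two different pairs of leaders with the same total weight are disjoint. For $0\le\ell\le\log W$, let the \emph{class} $C_\ell$ consist of the leaders with weight in $[2^\ell,2^{\ell+1})$, and put $K_\ell:=\lfloor W/2^\ell\rfloor$. Then
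\begin{equation}\label{eq:K}
|S_c\cap C_\ell|\le K_\ell\qquad\text{for all attainable $c$ and all $\ell$.}
\end{equation}

\subsection{The Compatibility Graph}

Let $H:=\lceil\log D\rceil$. Each leader $b$ independently receives a \emph{level} $h(b)\in[H]$, where $\Pr[h(b)\ge t]=2^{-t}$ for $t\in[H]$. For $\ell=0,1,\dots$ in this order, we define the arcs leaving $C_\ell$ and a set $G_\ell\subseteq C_\ell$ of \emph{good} leaders. Whenever pairs are sorted, ties are broken by a fixed rule that ignores the levels.
\begin{enumerate}
\item \emph{Inner arcs.} For each $s$, sort the pairs $\{a,b\}\subseteq C_\ell$ of total weight $s$ by non-increasing profit. For each of the first $K_\ell$ pairs, add the arcs $(a,b)$ and $(b,a)$.
\item \emph{Cross arcs.} For each $\ell'<\ell$ and each $s$, sort the pairs $(a,b)\in C_\ell\times G_{\ell'}$ of total weight $s$ by non-increasing profit. Add the arc $(a,b)$ if fewer than $K_\ell$ earlier pairs $(a',b')$ of this list satisfy $h(b')>h(b)$.
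\item Let $G_\ell$ be the set of leaders in $C_\ell$ with out-degree at most $\sqrt W$.
\end{enumerate}
Let $G:=\bigcup_\ell G_\ell$. The other leaders are \emph{bad}.

\begin{lemma}[Sparsity]\label{lem:sparse}
The graph can be built in time $\Ot(D^2)$. In expectation it has $\Ot(W)$ arcs and $\Ot(\sqrt W)$ bad leaders.
\end{lemma}
\begin{proof}
Every pair of leaders occurs in at most one list. After sorting, we scan each list while keeping one counter per level. This takes time $\Ot(D^2)$.

Pairs within $C_\ell$ have at most $2^{\ell+1}$ different total weights. So $C_\ell$ has at most $2\cdot2^{\ell+1}K_\ell\le4W$ inner arcs.

Now fix $\ell'<\ell$. By induction, $G_{\ell'}$ depends only on the levels in the classes below $\ell'$. Condition on these levels. This fixes the lists for $C_\ell\times G_{\ell'}$, while the levels in $G_{\ell'}$ remain independent with their original distribution. Consider one list, and note that its pairs have distinct second entries. Fix $t<H$ and condition on which of its pairs satisfy $h(b)\ge t$. Each of these independently satisfies $h(b)>t$ with probability $1/2$, which we call a success. The arcs with $h(b)=t$ are exactly the failures preceded by fewer than $K_\ell$ successes. Their expected number is at most $K_\ell$, the expected number of tails before the $K_\ell$-th head in fair coin flips. For $t=H$, the list contains in expectation at most $D2^{-H}\le1\le K_\ell$ pairs with $h(b)=H$.

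There are at most $2^\ell+2^{\ell'}\le2^{\ell+1}$ nonempty lists. Hence the expected number of arcs from $C_\ell$ to $G_{\ell'}$ is at most $2W(H+1)$. Summing over $O(\log^2W)$ pairs of classes gives $\Ot(W)$ arcs. Every bad leader has more than $\sqrt W$ outgoing arcs, which gives the last claim.
\end{proof}

A \emph{block} is a set $\{b\in G_\ell: h(b)=t\}$. An order of $G$ is \emph{admissible} if it lists the blocks by decreasing $\ell$, and for equal $\ell$ by decreasing $t$. The order inside each block is arbitrary.

\begin{lemma}[Path Lemma]\label{lem:path}
Fix an admissible order and an attainable $c$. If $a$ is immediately followed by $b$ among the elements of $S_c\cap G$, then $(a,b)$ is an arc.
\end{lemma}
\begin{proof}
Let $a\in G_\ell$ and $b\in G_{\ell'}$, so that $\ell'\le\ell$. Suppose that $(a,b)$ is not an arc.

\emph{Case 1: $\ell'=\ell$.} There are $K_\ell$ other pairs in $C_\ell$ of weight $w_a+w_b$ and profit at least $p_a+p_b$. They are disjoint from each other and from $\{a,b\}$. By Fact~\ref{fact:ex}, each of them contains an element of $S_c$. Thus $|S_c\cap C_\ell|\ge K_\ell+2$, contradicting~\eqref{eq:K}.

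\emph{Case 2: $\ell'<\ell$.} There are $K_\ell$ pairs $(a',b')\in C_\ell\times G_{\ell'}$ of weight $w_a+w_b$ and profit at least $p_a+p_b$ with $h(b')>h(b)$. Each such $b'$ precedes $b$ in the admissible order. Since $b$ is the first element of $S_c\cap G_{\ell'}$, we have $b'\notin S_c$. Fact~\ref{fact:ex} therefore forces $a'\in S_c$. These leaders $a'$ differ from each other and from $a$. Thus $|S_c\cap C_\ell|\ge K_\ell+1$, again contradicting~\eqref{eq:K}.
\end{proof}

\subsection{The Algorithm}

We process items one at a time, and write $P$ for the set of items processed so far. For $z\in[W]$, the cell $T[z]$ is undefined or stores a subset of $P$ of weight $z$. Initially $T[0]=\emptyset$ and all other cells are undefined. A stored set is represented by its profit and an immutable linked list of its items, most recent first. So it can be extended by one item in constant time.

To \emph{process an item $b$ from a set $Z$ of defined cells}, we first form the sets $T[z]\cup\{b\}$ for all $z\in Z$ with $z+w_b\le W$. Each of them then replaces $T[z+w_b]$ if that cell is undefined or has smaller profit. Bellman's algorithm takes $Z$ to be all defined cells. We maintain only the following invariant:
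\begin{equation}\label{eq:inv}
T[w(S_c\cap P)]=S_c\cap P\qquad\text{for every attainable $c$.}
\end{equation}

\begin{lemma}\label{lem:inv}
Processing $b$ from $Z$ preserves~\eqref{eq:inv}, provided that $w(S_c\cap P)\in Z$ for every attainable $c$ with $b\in S_c$.
\end{lemma}
\begin{proof}
Let $P'=P\cup\{b\}$ and $X=S_c\cap P'$. If $b\notin S_c$ then $X$ is already stored, and otherwise $X$ is formed in this step. By Fact~\ref{fact:ex}, $X$ is strictly more profitable than every other subset of $P'$ of the same weight. So $X$ is stored after the step.
\end{proof}

We choose $Z$ by means of labels. In a \emph{guided pass} over a set $B$ of items there are $O(W)$ labels, and each label $\lambda$ has a fixed list $N(\lambda)$ of at most $d$ items. Every defined cell carries a label. We process $B$ in a fresh uniformly random order, and we process each $b$ from the cells whose current label lists $b$. When a cell is overwritten by $T[z]\cup\{b\}$, its new label is computed in constant time from $b$ and the label that $T[z]$ had before this step.

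\begin{lemma}\label{lem:pass}
A guided pass takes expected time $\Ot(|B|+(d+1)W)$.
\end{lemma}
\begin{proof}
In time $O(|B|+(d+1)W)$ we compute for each $b\in B$ the labels that list it. For each label we maintain a doubly linked list of the cells that carry it. Processing $b$ from $Z$ then takes time $O(1+|Z|)$ plus the number of labels listing $b$. The latter numbers sum to $O(dW)$.

Condition on the execution up to a moment at which $u$ items of $B$ remain. The next item is uniform among these. So each cell belongs to the next set $Z$ with probability at most $d/u$. The expected total size of all sets $Z$ is therefore at most $\sum_{u=1}^{|B|}(W+1)d/u=\Ot(dW)$.
\end{proof}

Call a weight \emph{good} if it is the weight of a good leader. Algorithm~\ref{alg:01} treats the good weights by guided passes and all other weights by Lemma~\ref{lem:equal}.

\begin{algorithm}[t]
\caption{Computes $p(S_c)$ for every attainable $c\in[W]$.}\label{alg:01}
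\begin{algorithmic}[1]
\State Build the compatibility graph and initialize $T$.
\For{each block $B$, in admissible order}\Comment{Phase 1}
  \State Run a guided pass over $B$, and additionally process each item from $T[0]=\emptyset$. The label of a nonempty set is its most recent item $a$, and $N(a)$ is the set of out-neighbors of $a$.
\EndFor
\For{$r=2,\dots,\lfloor\sqrt W\rfloor$}\Comment{Phase $r$}
  \State Let $B_r$ be the set of items of rank $r$ and good weight.
  \State Give each defined cell $T[z]$ the label $z$. Let $N(z)$ consist of all $b\in B_r$ such that $T[z]$ contains the item of weight $w_b$ and rank $r-1$.
  \State Run a guided pass over $B_r$ in which new sets inherit the label of their source.
\EndFor
\State Let $F[z]:=p(T[z])$, or $F[z]:=-\infty$ if $T[z]$ is undefined.
\For{each item weight that is not good}\Comment{Final phase}
  \State Update $F$ with the items of this weight, using Lemma~\ref{lem:equal}.
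\EndFor
\State \Return $F$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:correct01}
Algorithm~\ref{alg:01} returns $F[c]=p(S_c)$ for attainable $c$, and $F[c]=-\infty$ otherwise.
\end{lemma}
\begin{proof}
We check the condition of Lemma~\ref{lem:inv} whenever an item $b\in S_c$ is processed.

Phase 1 processes $G$ in an admissible order. If $S_c\cap P$ is empty, the condition holds because $b$ is processed from $T[0]$. Otherwise the cell storing $S_c\cap P$ is labeled by the element $a$ of $S_c\cap G$ that immediately precedes $b$. Then $b\in N(a)$ by Lemma~\ref{lem:path}.

In Phase $r\ge2$, a set with label $z$ consists of the set stored in $T[z]$ at the start of the phase together with some items of $B_r$. Since $S_c$ is closed, it contains the item of weight $w_b$ and rank $r-1$, which was processed in the previous phase. Hence the label $z$ of the cell storing $S_c\cap P$ satisfies $b\in N(z)$.

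So~\eqref{eq:inv} holds before the final phase. Good weights exceed $\sqrt W$ and $S_c$ is closed, so $S_c$ has no item of good weight and rank above $\sqrt W$. Thus $S_c\setminus P$ is a closed set of items whose weights are not good. The final phase considers every extension of a stored set by such a set, which gives $F[c]\ge p(S_c)$. Conversely, every finite value $F[c]$ is the profit of a subset of weight $c$.
\end{proof}

\begin{lemma}\label{lem:time01}
Algorithm~\ref{alg:01} runs in expected time $\Ot(n+D^2+W^{1.5})$.
\end{lemma}
\begin{proof}
Computing the ranks and the graph takes time $\Ot(n+D^2)$. Phase 1 consists of polylogarithmically many passes. Its labels are good leaders, of which there are at most $W$, and their lists have length at most $\sqrt W$. The cell $T[0]$ adds constant time per item. By Lemma~\ref{lem:pass}, Phase 1 takes expected time $\Ot(W^{1.5})$.

Every stored set is closed, because an item of rank $r\ge2$ is added only to sets that contain its predecessor. A closed set of weight at most $W$ that uses only good weights has at most $d_r:=\sqrt W/(r-1)$ items of rank $r-1$. At the start of Phase $r$ these items are at the front of its linked list. So the lists $N(z)$ have length at most $d_r$ and are built in time $O((d_r+1)W)$. By Lemma~\ref{lem:pass}, the phases $r\ge2$ take total expected time
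\[
\sum_{r=2}^{\lfloor\sqrt W\rfloor}\Ot\Big(|B_r|+W+\frac{W^{1.5}}{r-1}\Big)=\Ot(n+W^{1.5}).
\]

A weight that is not good is at most $\sqrt W$ or belongs to a bad leader. By Lemma~\ref{lem:sparse} there are $\Ot(\sqrt W)$ such weights in expectation. So the final phase takes expected time $\Ot(n+W^{1.5})$.
\end{proof}

To obtain a worst-case bound, stop a run that exceeds twice the bound on its expected time, and restart with new levels and new orders. With high probability one of $O(\log(n+W))$ runs finishes. This proves Theorem~\ref{thm:exactweight}.

\subsection{Solution Reconstruction}

We store the maximizing indices of the final phase. Following them backwards from $F[c]$ gives the items whose weights are not good, and ends in a cell of $T$. The linked list of that cell contains the remaining items. This does not increase the asymptotic running time.

\section{Exact Algorithm for \UKS{}}\label{sec:unb}

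We derive Theorem~\ref{thm:unb} from a result on integer programs.

\begin{theorem}\label{thm:ilp}
Let $m\ge1$ and $j\ge2$ be constant integers. Let $A\in\Z^{m\times n}$ have entries of absolute value at most $\Delta\ge1$, and let $b\in\Z^m$ and $p\in\Z^n$. If $\max\{p^Tx:Ax=b,\ x\in\N^n\}$ is feasible and bounded, then an optimal solution can be found deterministically in time $\Ot(n^j+\Delta^{m(1+1/j)})$.
\end{theorem}

For the bound in terms of $w_{\max}$, let $A$ be the row of weights, add an item of weight $1$ and profit $0$, and put $b=W$. For the bound in terms of $p_{\max}$, the minimum weight needed for profit at least $\alpha$ is found by maximizing $-\sum_iw_ix_i$ subject to $\sum_ip_ix_i-x_{n+1}=\alpha$. A binary search over $\alpha\in[Wp_{\max}]$ then yields $\OPT$. All these programs are feasible and bounded.

\subsection{Preparations}

For $x,y\in\N^n$, write $x\succ y$ if $(p^Tx,-\|x\|_1,x_1,\dots,x_n)$ is lexicographically larger than the corresponding tuple of $y$. This is a total order, and it is preserved by adding the same vector to both sides. We call $Ax$ the \emph{sum} of $x$. A vector is \emph{canonical} if it is $\succ$-largest among all vectors in $\N^n$ with its sum. A feasible and bounded program has a canonical solution, and this solution is optimal. We apply these notions to sets through their indicator vectors.

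The next lemma collects standard properties, compare~\cite{ES06,EW20,DMZ23}.

\begin{lemma}\label{lem:canon}
Let $x$ be canonical.
\begin{enumerate}
\item[(i)] Every $y\in\N^n$ with $y\le x$ is canonical. In particular, distinct such vectors have distinct sums.
\item[(ii)] $|\supp(x)|\le\kappa$ for some $\kappa=O(\log(2\Delta))$ that depends only on $m$ and $\Delta$.
\item[(iii)] $\|x\|_1\le(\|Ax\|_\infty+4m\Delta+1)^m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $y'\succ y$ had the same sum as $y$, then $x-y+y'\succ x$ would have the same sum as $x$.

(ii) Let $s=|\supp(x)|$. By (i), the subsets of the support have distinct sums. Hence $2^s\le(2s\Delta+1)^m$, which gives $s=O(\log(2\Delta))$.

(iii) Let $t=\|x\|_1\ge1$. List the columns of $A$ with the multiplicities given by $x$, and subtract $Ax/t$ from each. The resulting vectors have infinity norm at most $2\Delta$ and sum to zero. By Lemma~\ref{lem:steinitz}, the listed columns can be ordered so that all their prefix sums lie within distance $2m\Delta$ of the segment from $0$ to $Ax$. By (i), these prefix sums are distinct integer points.
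\end{proof}

\begin{lemma}[Orientation]\label{lem:orient}
Let $\mathcal H$ be a family of at most $M$ sets of size $j$. In time $\Ot(M)$ we can assign lists $N(\sigma)$ of at most $(j!\,M)^{1/j}$ elements to the $(j-1)$-sets $\sigma$, such that every $e\in\mathcal H$ equals $\sigma\cup\{i\}$ for some $\sigma$ and some $i\in N(\sigma)$. Only nonempty lists are stored.
\end{lemma}
\begin{proof}
The \emph{degree} of a $(j-1)$-set is the number of members that contain it. We claim that a nonempty family in which all positive degrees are at least $d$ has at least $d^j/j!$ members. For $j=1$ this is immediate. For $j\ge2$, at least $d$ elements occur in the family. For each such element $v$, the family $\{e\setminus\{v\}:v\in e\}$ again has all positive degrees at least $d$. By induction, $v$ lies in at least $d^{j-1}/(j-1)!$ members. Summing over $v$ counts each member $j$ times, which proves the claim.

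So every nonempty subfamily of $\mathcal H$ has a set $\sigma$ of positive degree at most $(j!\,M)^{1/j}$. We repeatedly pick a set $\sigma$ of smallest positive degree, put into $N(\sigma)$ all $i$ for which $\sigma\cup\{i\}$ is still present, and delete these members. No set is picked twice. Each deletion changes $j$ degrees, so a priority queue gives time $\Ot(M)$.
\end{proof}

\subsection{The Algorithm}

We first find all possible supports and then determine the multiplicities. Assume $\kappa\ge j$. We only handle vectors with support of size at most $\kappa$, so they can be stored and compared in time $\Ot(1)$. To \emph{prune} a collection of vectors means to keep only the $\succ$-largest vector of each sum. Pruning never removes a canonical vector.

\begin{lemma}\label{lem:supports}
In time $\Ot(n^j+\Delta^{m(1+1/j)})$ we can compute a family of $\Ot(\Delta^m)$ sets, each of size at most $\kappa$, that contains all canonical sets.
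\end{lemma}
\begin{proof}
For $0\le t\le j$, obtain $\mathcal F_t$ by pruning the collection of all $t$-subsets of $\{1,\dots,n\}$. This takes time $\Ot(n^j)$. We have $|\mathcal F_j|\le(2j\Delta+1)^m$, so Lemma~\ref{lem:orient} applied to $\mathcal F_j$ gives lists of length $O(\Delta^{m/j})$. For a set $X$, let $\sigma(X)$ consist of its $j-1$ smallest elements. For $t=j,\dots,\kappa-1$, obtain $\mathcal F_{t+1}$ by pruning
\[
\{X\cup\{i\}: X\in\mathcal F_t,\ i\in N(\sigma(X))\setminus X\}.
\]
We return $\bigcup_t\mathcal F_t$. Each $\mathcal F_t$ has at most $(2\kappa\Delta+1)^m=\Ot(\Delta^m)$ members, which gives the bounds on size and time.

We show by induction that $\mathcal F_t$ contains all canonical $t$-sets. This is clear for $t\le j$. Let $Y$ be canonical of size $t+1>j$, and let $e$ consist of its $j$ smallest elements. By Lemma~\ref{lem:canon}(i), $e\in\mathcal F_j$. So $e=\sigma\cup\{i\}$ for some $i\in N(\sigma)$. The set $X=Y\setminus\{i\}$ is canonical, hence $X\in\mathcal F_t$. Its $j-1$ smallest elements are $e\setminus\{i\}=\sigma$. Therefore $Y$ is generated from $X$, and it survives pruning. By Lemma~\ref{lem:canon}(ii), no canonical set has more than $\kappa$ elements.
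\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ilp}]
Let $x$ be the canonical solution and $Y=\supp(x)$. Put $\tau:=\lceil m\log(\|b\|_\infty+4m\Delta+1)\rceil$ and $x^{(t)}:=\lceil x/2^t\rceil$, rounded entrywise. Then $x^{(0)}=x$, and $x^{(\tau)}=\one_Y$ by Lemma~\ref{lem:canon}(iii). Call a vector $y$ \emph{$t$-close} if $\|Ay-b/2^t\|_\infty\le\kappa\Delta$.

We start with the collection $\mathcal X$ of indicator vectors from Lemma~\ref{lem:supports}. For $t=\tau-1,\dots,0$ we do the following.
\begin{enumerate}
\item Replace every $y\in\mathcal X$ by $2y-\one_{\supp(y)}$.
\item Repeat $\kappa$ times: add to $\mathcal X$ all vectors $y+\one_{\{i\}}$ with $y\in\mathcal X$ and $i\in\supp(y)$, discard the vectors that are not $t$-close, and prune.
\end{enumerate}
Finally we return the vector of sum $b$ in $\mathcal X$. Supports never grow, and $\mathcal X$ always has size $\Ot(\Delta^m)$. So these steps take time $\Ot(\Delta^m)$.

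We claim that $x^{(t)}\in\mathcal X$ after iteration $t$. Initially $x^{(\tau)}=\one_Y\in\mathcal X$, since $\one_Y\le x$ is canonical. Suppose that $x^{(t+1)}\in\mathcal X$. Its support is $Y$, so step 1 creates $u=2x^{(t+1)}-\one_Y$. The difference $x^{(t)}-u$ is a 0-1 vector supported on $Y$, so at most $\kappa$ increments lead from $u$ to $x^{(t)}$. Every integer vector $y$ with $u\le y\le x^{(t)}$ has support $Y$, and it is canonical because $y\le x$. It also satisfies $|y_i-x_i/2^t|\le1$ for all $i\in Y$, so it is $t$-close. Hence none of these vectors is removed once it is generated, and step 2 produces $x^{(t)}$. For $t=0$ this shows that we return $x$.
\end{proof}

\section{Exact Algorithm for \UKS{} with Small Profits}\label{sec:small}

We now prove Theorem~\ref{thm:small}. A point $(w,p)$ \emph{dominates} $(w',p')$ if $w\le w'$ and $p\ge p'$. The \emph{Pareto front} of a set consists of its points that are not dominated by another of its points.

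\subsection{Convolution with a Sparse Operand}

The following lemma adapts the method of~\cite{CDXZ22}, which counts solutions modulo a random prime and subtracts the false positives.

\begin{lemma}\label{lem:pareto}
Given nonempty sets $A,R\subseteq[M]^2$ with $|A|=n$, the Pareto front of $A+R$ can be computed in expected time $\Ot(n+|R|+M\sqrt n)$.
\end{lemma}
\begin{proof}
For $-M\le i\le2M$, put $B[i]:=M+1+\max\{p:(w,p)\in R,\ w\le i\}$, or $B[i]:=0$ if there is no such point. Then $B$ is non-decreasing with values in $[2M+1]$. It suffices to compute $C[k]:=\max_{(w,p)\in A}(p+B[k-w])$ for $k\in[2M]$. Indeed, the points $(k,C[k]-M-1)$ with $C[k]>M$ have the same Pareto front as $A+R$.

Define $C_t$ like $C$, but with $\lfloor p/2^t\rfloor$ and $\lfloor B[i]/2^t\rfloor$ in place of $p$ and $B[i]$. Then $C_t$ is non-decreasing, $C_t=0$ for some $t=O(\log M)$, and $C_t[k]-2C_{t+1}[k]\in\{0,1,2\}$. So we obtain $C_t$ from $C_{t+1}$ by solving the following task three times, on the scaled inputs: given a non-decreasing array $E[0,\dots,2M]$ with values in $[O(M)]$, count for every $k$ the points $a=(w,p)$ of the multiset $A$ for which
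\[
d_a(k):=p+B[k-w]-E[k]
\]
is zero.

Let $Q=\lceil\sqrt n\rceil+1$ and pick a uniformly random prime $q\in[Q,2Q]$. Multiply $\sum_{(w,p)\in A}X^wY^{p\bmod q}$ by $\sum_iX^{i+M}Y^{B[i]\bmod q}$, using the fast Fourier transform. In time $\Ot(n+MQ)$ this gives, for every $k$, the number of $a$ with $d_a(k)\equiv0\pmod q$. It remains to list and subtract the pairs $(a,k)$ for which $d_a(k)$ is a nonzero multiple of $q$.

Fix $a=(w,p)$. By monotonicity, for all $k$ in an interval $I=[k_1,k_2]$ the value $d_a(k)$ lies in
\[
J_I:=\big[\,p+B[k_1-w]-E[k_2],\ \ p+B[k_2-w]-E[k_1]\,\big].
\]
We traverse a balanced binary tree of intervals over $[2M]$ from the root, and we stop at $I$ if $J_I$ contains no nonzero multiple of $q$. The leaves that pass this test are exactly the indices $k$ that we want.

The intervals $I$ of one depth are disjoint. So, by telescoping, their ranges $J_I$ contain $O(M)$ integers in total, counted with multiplicity. A nonzero integer of absolute value $O(M)$ has $O(\log M)$ prime factors, and $[Q,2Q]$ contains $\Omega(Q/\log Q)$ primes. Hence $\Ot(M/Q)$ intervals pass the test in expectation. Over all $a$, the traversals take expected time $\Ot(n+nM/Q)=\Ot(n+M\sqrt n)$.
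\end{proof}

\subsection{The Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $L=w_{\max}+p_{\max}$, and let $A$ consist of $(0,0)$ and the points $(w_i,p_i)$. By Lemma~\ref{lem:canon}(ii), some optimal solution $x$ has support of size at most $\kappa=O(\log L)$. We have $W-L\le w(x)\le W$, since no further item fits, and $P_0\le p(x)\le P_0+L$.

Let $x^{(t)}:=\lfloor x/2^t\rfloor$. Then $x^{(t)}$ arises from $2x^{(t+1)}$ by adding at most $\kappa$ items. Every integer vector $u$ with $2x^{(t+1)}\le u\le x^{(t)}$ satisfies $\|u-x/2^t\|_1\le2\kappa$. So $(w(u),p(u))$ lies in the box $\mathcal B_t$ of integer points within infinity distance $(2\kappa+1)L$ of $2^{-t}(W,P_0)$.

Let $w^-$ be the smallest first coordinate and $p^+$ the largest second coordinate in $\mathcal B_t$. To \emph{clip} a set to $\mathcal B_t$, we replace each point $(w,p)$ by $(\max\{w,w^-\},\min\{p,p^+\})$, discard the points outside $\mathcal B_t$, and keep the Pareto front. A point of $\mathcal B_t$ that is dominated by the set before clipping is still dominated afterwards.

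Let $\tau=\lceil\log(W+1)\rceil$, so that $x^{(\tau)}=0$. Start with $R=\{(0,0)\}$. For $t=\tau-1,\dots,0$ we do the following.
\begin{enumerate}
\item Multiply every point of $R$ by $2$, and clip to $\mathcal B_t$.
\item Repeat $\kappa$ times: replace $R$ by the Pareto front of $A+R$, and clip to $\mathcal B_t$.
\end{enumerate}
Every point of $R$ is always dominated by $(w(y),p(y))$ for some $y\in\N^n$. By induction, after iteration $t$ some point of $R$ dominates $(w(x^{(t)}),p(x^{(t)}))$. Hence in the end $\OPT=\max\{p:(w,p)\in R,\ w\le W\}$.

After translating $R$, each of the $\tau\kappa$ sums is an instance of Lemma~\ref{lem:pareto} with $M=O(\kappa L)$. This gives the running time. To find a solution, we store all sets $R$ and trace the optimal point backwards. Undoing one addition takes $|A|$ binary searches in the previous set, and undoing a doubling takes one.
\end{proof}

\section{Approximation Schemes for \UKS{}}\label{sec:apx}

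\subsection{Preparations}

Assume $\eps\le1/2$. A \emph{bundle} consists of $2^t$ copies of one item, for some $t\in\N$, and has weight at most $W$ and profit greater than $\eps P_0$. Its profit is then at most $\OPT\le2P_0$. So each item gives rise to $O(\log(1/\eps))$ bundles.

\begin{lemma}\label{lem:bundles}
There is a feasible solution of profit at least $\OPT-5\eps P_0$ that consists of at most $q$ bundles, where $q=O(\log^2(1/\eps))$ depends only on $\eps$.
\end{lemma}
\begin{proof}
Call an item \emph{cheap} if its profit is at most $\eps P_0$, and \emph{expensive} otherwise. Take an optimal solution. Replace its cheap items by as many copies of a cheap item with the best ratio $p_i/w_i$ as fit into their total weight. This loses at most $\eps P_0$.

The solution has at most $2/\eps$ expensive items. Rounding the profits of expensive items down to multiples of $\eps^2P_0$ therefore loses at most $2\eps P_0$. In this unit, the rounded profits are integers of size at most $2/\eps^2$. Consider the program that minimizes the weight of a multiset of expensive items, subject to having the same rounded profit as the present one. By Lemma~\ref{lem:canon}(ii), it has an optimal solution with support of size $O(\log(1/\eps))$. We substitute this solution, which does not increase the weight.

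We now have a feasible solution with $O(\log(1/\eps))$ distinct items and profit at least $\OPT-3\eps P_0$. Split each multiplicity into distinct powers of two. The parts that are not bundles all come from the single cheap item, and their profits sum to at most $2\eps P_0$. We drop them.
\end{proof}

\subsection{The Algorithms}

\begin{proof}[Proof of Theorem~\ref{thm:apx}]
Form an instance of \UKS{} whose items are the $\Ot(n)$ bundles. A bundle of profit $p$ gets the profit $\lfloor pq/(\eps P_0)\rfloor$, a positive integer of size $\Ot(1/\eps)$. The solution of Lemma~\ref{lem:bundles} loses at most $\eps P_0$ by this rounding. So an optimal solution of the new instance has true profit at least $\OPT-6\eps P_0\ge(1-6\eps)\OPT$. Theorem~\ref{thm:unb} finds one in time $\Ot(n^j+(1/\eps)^{1+1/j})$.

For the weak scheme, we also replace each bundle weight $w$ by $\lceil wq/(\eps W)\rceil$ and the capacity by $\lfloor(1+\eps)q/\eps\rfloor$. The solution of Lemma~\ref{lem:bundles} remains feasible, since its new weight is an integer of size at most $q/\eps+q$. Conversely, every feasible solution of the new instance has true weight at most $(1+\eps)W$. All weights and profits are now $\Ot(1/\eps)$, so Theorem~\ref{thm:small} solves the instance in expected time $\Ot(n+\sqrt n/\eps)$.

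Running both algorithms with $\eps/6$ in place of $\eps$ completes the proof.
\end{proof}

\end{document}
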